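\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frz}{\mathfrak{z}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\geo}{\mathrm{geo}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

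\title{Bounded Selmer ranks for symmetric powers over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Bloch--Kato Selmer ranks of the odd symmetric powers of a non-isotrivial elliptic curve over a global function field are bounded independently of the power. In fact, all eigenspaces of Frobenius on the parabolic cohomology of the $k$-th symmetric power have dimension bounded independently of $k$ and of the eigenvalue. The explicit formula gives only $O(k/\log k)$. For a geometrically irreducible $\ell$-adic sheaf of any rank with infinite geometric monodromy, we save a full power of $k$. As applications, we bound the rank of the algebraic cycles in the symmetric part of the cohomology of Kuga--Sato varieties over $\bar\F_p$, and the multiplicities of irreducible subrepresentations of Scholl's Galois representations.
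\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of main results}

Let $A$ be an elliptic curve over a global field $F$, and let $V=H^1(A_{F^s},\Q_\ell)$. For odd $k$, the representation
\[
V_k:=\Sym^kV\left(\tfrac{k+1}{2}\right)
\]
has weight $-1$, and its Bloch--Kato Selmer group $H^1_f(F,V_k)$ governs the central behaviour of the $k$-th symmetric power $L$-function of $A$. A basic question is whether the dimension of this group stays bounded as $k$ grows. For $F=\Q$ and $A$ with complex multiplication, the central values of the powers of the Hecke character were studied by Greenberg \cite{Gre83}. For curves without complex multiplication, see the computations in \cite{MW06}. In this paper we answer the question when $F$ is a function field and $A$ is not isotrivial.

Over function fields, the best general bound that we know of comes from the explicit formula, as used by Brumer \cite{Bru92}. The $L$-function is a polynomial of degree $O(k)$, and this method bounds the multiplicity of each zero, hence the Selmer rank, by $O(k/\log k)$. Ulmer \cite{Ulm02} showed that the analogous bound in Kummer towers is attained. So an improvement has to use something special to symmetric powers.

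We now fix the setting. Let $F$ be the function field of a smooth projective geometrically connected curve $C$ over $\F_q$, of characteristic $p$. Let $\ell\neq p$ be a prime and $E$ a finite extension of $\Q_\ell$. Put $G_F^{\geo}=\Gal(F^s/F\bar\F_q)$. For a continuous $E$-linear representation $W$ of $G_F$, unramified at almost all places, define
\[
H^1_!(W):=\ker\Big(H^1(G_F^{\geo},W)\to\prod_v H^1(I_v,W)\Big),
\]
where $I_v$ runs over the inertia groups. If $W$ is unramified on the open subcurve $j:U\hookrightarrow C$, this is the parabolic cohomology $H^1(C_{\bar\F_q},j_*W)$. It carries the geometric Frobenius $\Fr$. For $\alpha\in\bar E$ we set
\[
m(W,\alpha):=\dim_{\bar E}\ker\big(\Fr-\alpha\mid H^1_!(W)\otimes_E\bar E\big).
\]
For a non-isotrivial elliptic curve and odd $k$, we have $\dim H^1_f(F,V_k)=m(\Sym^kV,q^{(k+1)/2})$; see \S\ref{ss:tate}.

\begin{theorem}\label{thm:elliptic}
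Let $A$ be a non-isotrivial elliptic curve over $F$, and $V=H^1(A_{F^s},\Q_\ell)$. There is a constant $B$ such that
\[
m(\Sym^kV,\alpha)\le B\qquad\text{for all }k\ge1\text{ and all }\alpha\in\bar\Q_\ell .
\]
In particular, $\dim H^1_f(F,V_k)\le B$ for every odd $k$.
\end{theorem}

This is the rank two case of the following theorem, which needs no purity assumption and no restriction on the ramification.

\begin{theorem}\label{thm:main}
Let $\rho:G_F\to\GL(V)$ be a continuous $E$-linear representation of dimension $n$, unramified at almost all places. Suppose that $\rho|_{G_F^{\geo}}$ is absolutely irreducible and has infinite image.
\begin{enumerate}[(i)]
\item There is a constant $B$ such that $m(\Sym^kV,\alpha)\le Bk^{n-2}$ for all $k\ge1$ and $\alpha\in\bar E$.
\item Suppose that the Zariski closure $G$ of $\rho(G_F^{\geo})$ is connected. Let $\lambda$ be the highest weight of $V$, let $V_{k\lambda}$ be the quotient of $\Sym^kV$ of highest weight $k\lambda$, and let $d$ be the dimension of the closed $G$-orbit in $\bbP(V^\vee)$. There is a constant $B$ such that $m(V_{k\lambda},\alpha)\le Bk^{d-1}$ for all $k\ge1$ and $\alpha\in\bar E$.
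\end{enumerate}
\end{theorem}

The coefficient systems in (i) and (ii) have dimension of order $k^{n-1}$ and $k^d$, so both bounds save a full power of $k$.

\begin{remark}\label{rem:limits}
Our theorems bound eigenspaces, which is what Selmer groups and algebraic cycles require. The order of vanishing of the $L$-function is the dimension of a \emph{generalized} eigenspace. The same bounds hold for it if Frobenius is semisimple, as is conjectured, or if its Jordan blocks have bounded size. We prove neither. Our constants are not effective, and we prove nothing about Selmer groups over number fields.
\end{remark}

\subsection{Overview of the proof of main results}

After a finite extension of $F$, the geometric monodromy group is a uniform pro-$\ell$ group $K$. The completed homology $M$ of the corresponding tower of curves is a finitely generated module over the Iwasawa algebra of $K$. Frobenius gives a $K$-linear automorphism $\Phi$ of $M$. The single pair $(M,\Phi)$ controls both the cohomology of all the symmetric powers and the cohomology of all the curves in the tower.

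The curves in the tower are used to show that $\Phi$ has no constant eigenvalue over the fraction field of the Iwasawa algebra. This reduces the theorem to bounding the kernels of non-zero measures $\delta$ on $K$, acting on $\Sym^kV$. As $\alpha$ varies, these measures stay in one finite-dimensional space.

To bound the kernels, we realize $\Sym^kV$ inside the analytic functions on a polydisc in $\bbP(V^\vee)$. There $\delta$ acts as a differential operator of infinite order, which depends continuously on $k\in\Z_\ell$. At the generic point of the polydisc, its reduction is a non-zero operator with constant coefficients and bounded order. The polynomial solutions of such an operator are easy to count.

Several of these ideas have earlier sources. Iwasawa modules of non-abelian towers of curves were used by Ellenberg \cite{Ell06} to study Selmer ranks. Calegari--Emerton \cite{CE09} used completed homology to bound multiplicities of automorphic forms, and Marshall \cite{Mar12} and Fu \cite{Fu24} did so in the weight aspect. For a single measure on an open subgroup of $\SL_2(\Z_\ell)$, the kernel bound is due to Fu, whose proof uses the work of Ardakov--Wadsley \cite{AW13}; see also \cite{GS24}. We need a bound that is uniform in the measure and holds for every monodromy group, and we prove it directly. Lemma \ref{lem:faithful} is a relative of the faithfulness theorem of \cite{AW14}. The use of a generic point follows Dwork--Robba \cite{DR77}.

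\subsection{Applications to cycles and to Galois representations}

\subsubsection*{Algebraic cycles on Kuga--Sato varieties}
Let $A$ be as in Theorem \ref{thm:elliptic}, and let $\calA\to U$ be its smooth model over an open subcurve $U\subset C$ of good reduction. For odd $k$, the group $H^1(U_{\bar\F_q},V_k)$ is a direct summand of $H^{k+1}(\calA^k_{\bar\F_q},\Q_\ell(\frac{k+1}{2}))$, where $\calA^k$ is the $k$-fold fibre power over $U$. We call it the symmetric part.

\begin{theorem}[Theorem \ref{thm:tate} and Corollary \ref{cor:cycles}]
The space of Tate classes in $H^1_!(V_k)$, over all finite extensions of $\F_q$, has dimension bounded independently of the odd integer $k$. So does the span of the projections to the symmetric part of the classes of algebraic cycles on $\calA^k_{\bar\F_q}$.
\end{theorem}

These spaces can be non-zero for every odd $k$; see Remark \ref{rem:CM}.

\subsubsection*{Multiplicities in Galois representations over number fields}
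An elliptic surface over a number field gives a sequence of Galois representations $H_k$ on the parabolic cohomology of the symmetric powers. For the elliptic surfaces of noncongruence subgroups these are Scholl's representations \cite{Sch85}. In general there is no Hecke algebra to separate their constituents, but a weak form of multiplicity one survives.

\begin{theorem}[Theorem \ref{thm:scholl}]
For a non-isotrivial elliptic surface over a number field, $\dim\Hom(\tau,H_k)$ is bounded independently of $k$ and of the irreducible Galois representation $\tau$.
\end{theorem}

\subsubsection*{Organization of the paper}
The kernel bound is proved in \S\ref{s:kernel}, which involves no arithmetic. In \S\ref{s:tower} we construct $(M,\Phi)$ and prove Theorems \ref{thm:elliptic} and \ref{thm:main}. The applications are in \S\ref{s:app}.

\subsubsection*{Notations and conventions}
We normalize $|\ell|=\ell^{-1}$. For $z=(z_1,\dots,z_d)$, the Tate algebra $E\langle z\rangle$ carries the Gauss norm $\|\cdot\|$. We use multi-index notation for $m\in\N^d$, where $\N$ contains $0$. Group cohomology is continuous cohomology.

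For a uniform pro-$\ell$ group $K$, put $K_r=K^{\ell^r}$ and $\Lambda_E=\calO_E[[K]][1/\ell]$. This ring is a left and right Noetherian domain \cite{Laz65}, \cite[Chapter 7]{DDMS}, so it has a skew field of fractions. We view its elements as bounded $E$-valued measures on $K$, with the norm $\|\cdot\|$ whose unit ball is $\calO_E[[K]]$.

\section{Measures acting on polynomials of large degree}\label{s:kernel}

In this section, we attach a differential operator to a measure on a small $\ell$-adic group, and we bound its space of polynomial solutions.

\subsection{The differential operator of a measure}\label{ss:hyp}

Fix a uniform pro-$\ell$ group $K$, integers $c,d\ge1$, and continuous maps
\[
J:K\to E\langle z\rangle,\qquad \varepsilon=(\varepsilon_1,\dots,\varepsilon_d):K\to E\langle z\rangle^d .
\]
For each $k\ge1$, fix a continuous representation $W_k$ of $K$. We make the following assumptions.
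\begin{enumerate}[(H1)]
\item $\|J(g)-1\|\le\ell^{-3}$ and $\|\varepsilon_i(g)\|\le\ell^{-3}$ for all $g$ and $i$.
\item The map $\varepsilon$ is injective.
\item $W_k$ is a subspace of the polynomials in $E[z]$ of degree at most $ck$, and
\[
g\cdot y=J(g)^k\,y(z+\varepsilon(g))\qquad(g\in K,\ y\in W_k).
\]
\end{enumerate}

By (H1), $J(g)^\kappa$ is defined for $\kappa\in\Z_\ell$ and is continuous in $(g,\kappa)$. For $\delta\in\Lambda_E$, $\kappa\in\Z_\ell$ and $m\in\N^d$, put
\[
b_m(\delta,\kappa):=\frac{1}{\ell^{|m|}\,m!}\int_K J(g)^\kappa\,\varepsilon(g)^m\,d\delta(g)\in E\langle z\rangle .
\]
Since $|m!|\ge\ell^{-|m|}$, we have
\begin{equation}\label{eq:decay}
\|b_m(\delta,\kappa)\|\le\ell^{-|m|}\|\delta\| .
\end{equation}
Let $D_i=\ell\,\partial/\partial z_i$, an operator of norm at most $\ell^{-1}$ on $E\langle z\rangle$. Taylor's formula and (H3) give
\begin{equation}\label{eq:operator}
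\delta\cdot y=\sum_{m}b_m(\delta,k)\,D^my\qquad(y\in W_k).
\end{equation}

\begin{lemma}\label{lem:faithful}
Let $\delta\in\Lambda_E$ and $\kappa\in\Z_\ell$. If $b_m(\delta,\kappa)=0$ for all $m$, then $\delta=0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the completion of the fraction field of $E\langle z\rangle$ for the Gauss norm. Integration against $\delta$ is a continuous $\Omega$-linear functional on $\mathcal C(K,\Omega)$. By (H2), the functions $\varepsilon_i:K\to\Omega$ separate points. Kaplansky's theorem \cite{Kap50} says that a point-separating unital algebra of continuous $\Omega$-valued functions on a profinite set is dense. So $\Omega[\varepsilon_1,\dots,\varepsilon_d]$ is dense in $\mathcal C(K,\Omega)$. Its product with the invertible function $J^\kappa$ is dense as well, and $\delta$ vanishes on this product.
\end{proof}

If $E'/E$ is finite, we extend $b_m(\cdot,\kappa)$ to $\Lambda_{E'}=\Lambda_E\otimes_EE'$ by linearity. Formula \eqref{eq:operator} remains valid on $W_k\otimes_EE'$. The next lemma says that the large coefficients occur in bounded order.

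\begin{lemma}\label{lem:order}
Let $S\subset\Lambda_E$ be a finite-dimensional subspace. There is an integer $e\ge1$ with the following property. For every finite $E'/E$, every non-zero $\delta\in S\otimes_EE'$ and every $\kappa\in\Z_\ell$,
\[
\|b_m(\delta,\kappa)\|<\max_{m'}\|b_{m'}(\delta,\kappa)\|\qquad\text{whenever }|m|\ge e .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:decay}, the function $(\delta,\kappa)\mapsto\max_m\|b_m(\delta,\kappa)\|$ is continuous on the compact set $\{\delta\in S:\|\delta\|=1\}\times\Z_\ell$. It is positive by Lemma \ref{lem:faithful}. Hence there is $\eta>0$ such that
\begin{equation}\label{eq:lower}
\max_m\|b_m(\delta,\kappa)\|\ge\eta\|\delta\|\qquad(\delta\in S,\ \kappa\in\Z_\ell).
\end{equation}

Now let $E'/E$ be finite. Choose a basis $(x_i)$ of $E'$ over $E$ such that $|\sum a_ix_i|=\max|a_ix_i|$ for $a_i\in E$. Write $\delta=\sum x_i\delta_i$ with $\delta_i\in S$, and put $N=\max_i|x_i|\,\|\delta_i\|>0$. Then
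\[
\|b_m(\delta,\kappa)\|=\max_i|x_i|\,\|b_m(\delta_i,\kappa)\| .
\]
By \eqref{eq:decay} this is at most $\ell^{-|m|}N$. By \eqref{eq:lower} its maximum over $m$ is at least $\eta N$. So any $e\ge1$ with $\ell^{-e}<\eta$ has the required property.
\end{proof}

\subsection{A uniform bound for kernels}

\begin{proposition}\label{prop:kernel}
Let $S\subset\Lambda_E$ be a finite-dimensional subspace, and let $e$ be as in Lemma \ref{lem:order}. For every finite $E'/E$, every non-zero $\delta\in S\otimes_EE'$ and every $k\ge1$,
\[
\dim_{E'}\ker\big(\delta\mid W_k\otimes_EE'\big)\le e\,(ck+1)^{d-1}.
\]
\end{proposition}

\begin{proof}
Write $b_m=b_m(\delta,k)$. After scaling $\delta$, we may assume that $\max_m\|b_m\|=1$. Let $\Omega$ be the fraction field of $E'\langle z\rangle$ with the Gauss valuation, $\calO_\Omega$ its valuation ring, and $\mathbf k$ its residue field. By Lemma \ref{lem:order},
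\[
\bar b(\xi):=\sum_m\bar b_m\,\xi^m\in\mathbf k[\xi_1,\dots,\xi_d]
\]
is a non-zero polynomial of degree less than $e$.

Let $I=\{\nu\in\N^d:|\nu|\le ck\}$, and let $\mathcal N$ be the kernel in the statement. Let $\mathcal U\subset\Omega^I$ be the $\Omega$-span of the vectors $(D^\nu y)_{\nu\in I}$ for $y\in\mathcal N$. Up to fixed non-zero scalars, the entries of this vector are the coefficients of $y(z+t)\in\Omega[t]$. Polynomials that are independent over $E'$ stay independent over $\Omega$, and translation by $z$ is an automorphism of $\Omega[t]$. Therefore $\dim_\Omega\mathcal U=\dim_{E'}\mathcal N$.

Extend vectors in $\Omega^I$ by zero outside $I$. Applying $D^\nu$ to \eqref{eq:operator} and using the Leibniz rule, we find that every $u\in\mathcal U$ satisfies
\begin{equation}\label{eq:leibniz}
\sum_m\ \sum_{0\le i\le\nu}\binom{\nu}{i}D^i(b_m)\,u_{m+\nu-i}=0\qquad(\nu\in\N^d).
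\end{equation}
Indeed, these relations are $\Omega$-linear in $u$ and hold for the spanning vectors.

The module $\mathcal U\cap\calO_\Omega^I$ is saturated in $\calO_\Omega^I$, so it is a direct summand. Its reduction $\bar{\mathcal U}\subset\mathbf k^I$ therefore has the same dimension as $\mathcal U$. For $i\ne0$ we have $\|D^i(b_m)\|\le\ell^{-1}$. Thus \eqref{eq:leibniz} reduces to
\[
\sum_m\bar b_m\,\bar u_{m+\nu}=0\qquad(\bar u\in\bar{\mathcal U},\ \nu\in\N^d).
\]
Regard $\bar u$ as the linear form $\xi^\nu\mapsto\bar u_\nu$ on polynomials of degree at most $ck$. It kills the linearly independent polynomials $\bar b(\xi)\xi^\nu$ with $|\nu|\le ck-e$. Hence
\[
\dim\bar{\mathcal U}\le\#\{\nu\in\N^d:ck-e<|\nu|\le ck\}\le e\,(ck+1)^{d-1}.\qedhere
\]
\end{proof}

\section{The completed homology of the monodromy tower}\label{s:tower}

In this section, $\rho$ is as in Theorem \ref{thm:main}. We first arrange the assumptions of \S\ref{ss:hyp}. We then study the Frobenius on completed homology and prove the main theorems.

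\subsection{Shrinking the monodromy group}\label{ss:shrink}

Put $H=\rho(G_F)$ and $H^{\geo}=\rho(G_F^{\geo})$. These are compact $\ell$-adic Lie groups. Let $\frh$ and $\frk$ be their Lie algebras over $\Q_\ell$, and let $G$ be the Zariski closure of $H^{\geo}$. Since $\rho$ is geometrically semisimple, the identity component of $G$ is semisimple \cite[Corollaire 1.3.9]{Del80}. In particular $n\ge2$, and $H^{\geo}$ contains only finitely many scalar matrices.

\begin{lemma}\label{lem:lie}
The Lie algebra $\frk$ is semisimple, and $\frh=\frk\oplus\frz$, where $\frz$ consists of scalar matrices.
\end{lemma}

\begin{proof}
The $E$-span of $\frk$ in $\mathrm{Lie}\,G$ is stable under $H^{\geo}$, hence under $G$. So it is an ideal of $\mathrm{Lie}\,G$ and is semisimple. The $E$-span of the radical of $\frk$ is a solvable ideal in it, and must be zero.

As $\frk$ is a semisimple ideal of $\frh$, we have $\frh=\frk\oplus\frz$, with $\frz$ the centralizer of $\frk$. The group $H^{\geo}$ preserves $\frz$. It acts trivially on $\frh/\frk$, because $H/H^{\geo}$ is abelian. So it acts trivially on $\frz$, and Schur's lemma applies.
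\end{proof}

We treat both parts of Theorem \ref{thm:main} together. In case (i), let $Y=\bbP(V^\vee)$ and $d=n-1$. In case (ii), let $Y\subset\bbP(V^\vee)$ be the closed $G$-orbit; it is stable under $H$, since $H$ normalizes $G$. Let $W_k$ be the image of $\Sym^kV$ in $H^0(Y,\calO(k))$. This is $\Sym^kV$ in case (i) and $V_{k\lambda}$ in case (ii).

After enlarging $E$, there is $s\in V$ such that $Y\cap\{s\neq0\}$ is an affine space, with coordinates $z_1,\dots,z_d$. In case (ii), we take $s$ to be a highest weight vector, and this open set is the big cell. The map $w\mapsto w/s^k$ embeds $W_k$ in the polynomials of degree at most $ck$, where $c$ is the largest degree of $v/s$ for $v\in V$.

The group $H$ acts on the function field $E(Y)=E(z)$. For $g\in H^{\geo}$, put
\[
J(g)=gs/s\in E[z],\qquad\varepsilon_i(g)=gz_i-z_i .
\]
Write $z_i=w_i/s^N$ with $w_i\in\Sym^NV$. Then $gz_i=J(g)^{-N}\,(gw_i)/s^N$. Hence, near $g=1$, both $J$ and $\varepsilon_i$ are continuous functions with values in $E\langle z\rangle$, and $J(1)=1$, $\varepsilon_i(1)=0$. Choose a uniform open subgroup $K\subset H^{\geo}$ that is small enough for (H1) to hold. Assumption (H3) holds by construction.

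\begin{lemma}
Assumption (H2) holds for $K$.
\end{lemma}

\begin{proof}
If $\varepsilon(g)=\varepsilon(g')$, then $h=g^{-1}g'$ acts trivially on $Y$. The affine cone over $Y$ is irreducible, so it lies in a single eigenspace of $h$. This cone spans $V^\vee$, by the irreducibility of $\rho|_{G_F^{\geo}}$. Thus $h$ is a scalar in $H^{\geo}$, and so has finite order. Since $K$ is torsion-free, $h=1$.
\end{proof}

Let $Z$ be the group of scalar matrices in $H$ with entries in the torsion-free group $1+\ell^2\calO_E$. By Lemma \ref{lem:lie}, $KZ$ is open in $H$. Also $KZ\cap H^{\geo}=K$, because $Z\cap H^{\geo}$ is finite and torsion-free.

Let $F'$ be the fixed field of $\rho^{-1}(KZ)$, and let $\F_{q^f}$ be its field of constants. Restriction embeds $H^1_!(W_k)$ in the corresponding group for $F'$. It sends the $\alpha$-eigenspace of $\Fr$ into the $\alpha^f$-eigenspace of $\Fr^f$. It is therefore enough to prove the bound over $F'$. From now on we replace $F$ by $F'$, so that
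\begin{equation}\label{eq:reduced}
\rho(G_F^{\geo})=K,\qquad\rho(G_F)=KZ .
\end{equation}
The irreducibility of $\rho$ will not be used again.

\subsection{The Iwasawa module and its Frobenius}

Let $X\subset C$ be the largest open subcurve on which $\rho$ is unramified. Put $\Gamma=\pi_1(X_{\bar\F_q})$, and let $\Gamma_\infty$ be the kernel of $\rho:\Gamma\to K$. Let $M$ be the maximal abelian pro-$\ell$ quotient of $\Gamma_\infty$. Conjugation makes $M$ a compact $\Z_\ell[[K]]$-module.

By \eqref{eq:reduced}, the geometric Frobenius has a lift $\sigma\in\pi_1(X)$ such that $\rho(\sigma)$ is a scalar $\mu$. The map $\gamma\mapsto\sigma^{-1}\gamma\sigma$ preserves $\Gamma_\infty$ and induces the identity on $K$. So it defines a $K$-linear automorphism $\Phi$ of $M$.

Let $\Gamma_r\subset\Gamma$ be the preimage of $K_r$. The closed subgroup of $\pi_1(X)$ generated by $\Gamma_r$ and $\sigma$ meets $\Gamma$ in $\Gamma_r$. It defines a finite \'etale cover $X_r\to X$ of degree $[K:K_r]$, which is geometrically connected over $\F_q$.

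\begin{proposition}\label{prop:control}
The $\Z_\ell[[K]]$-module $M$ is finitely generated. Let $E'/E$ be finite.
\begin{enumerate}[(i)]
\item There is an injection $H^1_!(W_k)\otimes_EE'\hookrightarrow\Hom_K(M,W_k\otimes_EE')$, under which $\Fr$ acts by $u\mapsto\mu^k\,u\circ\Phi$.
\item There is an isomorphism $H^1(X_{r,\bar\F_q},E')\cong\Hom_K(M,E'[K/K_r])$, under which $\Fr$ acts by $u\mapsto u\circ\Phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a continuous representation $W$ of $K$ over $E'$ or $\F_\ell$, the inflation-restriction sequence reads
\[
0\to H^1(K,W)\to H^1(\Gamma,W)\to\Hom_K(M,W)\to H^2(K,W).
\]
For $W=\F_\ell$, the groups $H^1(\Gamma,W)$ and $H^2(K,W)$ are finite. So $\Hom_K(M,\F_\ell)$ is finite, and $M$ is finitely generated by Nakayama's lemma.

If $W$ is finite-dimensional over $E'$, then $H^i(K,W)=H^i(\frk,W)^K$ by Lazard's theorem \cite[V.2.4.10]{Laz65}. This vanishes for $i=1,2$ by Whitehead's lemmas, as $\frk$ is semisimple. Thus $H^1(\Gamma,W)\cong\Hom_K(M,W)$.

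Classes in $H^1_!(W_k)$ are unramified on $X$, so they lie in $H^1(\Gamma,W_k)$. Frobenius sends a cocycle $u$ to $\gamma\mapsto\sigma\cdot u(\sigma^{-1}\gamma\sigma)$, and $\sigma$ acts on $W_k$ by $\mu^k$. This proves (i). The same argument for $\Gamma_r$ with trivial coefficients gives $H^1(\Gamma_r,E')\cong\Hom_{K_r}(M,E')$, and (ii) follows by Frobenius reciprocity.
\end{proof}

\subsection{Frobenius has no constant eigenvalue}

The following consequence of Weil's theorem is standard. The argument is that of Drinfeld--Vl\u{a}du\c{t} \cite{DV83}; see also \cite{Ser97}.

\begin{lemma}\label{lem:weil}
Let $C'$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$. For every integer $T\ge1$, each eigenvalue of Frobenius on $H^1(C'_{\bar\F_q},\Q_\ell)$ has multiplicity at most $4g/T+8q^{T/2}$.
\end{lemma}

\begin{proof}
Write the eigenvalues as $\sqrt q\,e^{i\theta_j}$, and put $N_a=\#C'(\F_{q^a})$. Then
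\[
\sum_je^{ia\theta_j}=q^{a/2}+q^{-a/2}-N_aq^{-a/2}\qquad(a\ge1).
\]
The Fej\'er kernel $\phi(\theta)=\sum_{|a|<T}(1-|a|/T)e^{ia\theta}$ is non-negative, and $\phi(0)=T$. Put
\[
P=2\sum_{a=1}^{T-1}\Big(1-\frac aT\Big)(q^{a/2}+q^{-a/2})\le4Tq^{T/2},\qquad
R=2\sum_{a=1}^{T-1}\Big(1-\frac aT\Big)N_aq^{-a/2}.
\]
From $0\le\sum_j\phi(\theta_j)=2g+P-R$ we get $R\le2g+P$. If $\sqrt q\,e^{i\theta}$ has multiplicity $m$, then
\[
mT\le\sum_j\phi(\theta_j-\theta)\le2g+P+R\le4g+2P.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:noconstant}
Let $E'/E$ be finite and let $\beta\in E'$. Every $\Z_\ell[[K]]$-linear map $u:M\to\Lambda_{E'}$ with $u\circ\Phi=\beta u$ is zero.
\end{proposition}

\begin{proof}
Let $h_r$ be the dimension of the $\beta$-eigenspace of $\Fr$ on $H^1(X_{r,\bar\F_q},E')$. We first show that
\begin{equation}\label{eq:sublinear}
h_r=o([K:K_r]).
\end{equation}
Let $C_r$ be the smooth compactification of $X_r$. The cover $C_r\to C$ is tame, since $K$ is pro-$\ell$ and $\ell\neq p$. By the Riemann--Hurwitz formula, its genus is $O([K:K_r])$. Lemma \ref{lem:weil}, with $T$ arbitrarily large, shows that $\beta$ has multiplicity $o([K:K_r])$ on $H^1(C_{r,\bar\F_q},E')$.

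The codimension of this space in $H^1(X_{r,\bar\F_q},E')$ is at most the number of geometric points of $C_r\smallsetminus X_r$. At a point $v\notin X$, the group $\rho(I_v)\subset K$ is non-trivial, hence infinite. The number of geometric points above a geometric point at $v$ is therefore $[K:K_r\rho(I_v)]=o([K:K_r])$. This proves \eqref{eq:sublinear}.

Suppose now that $u\neq0$. Choose a non-zero $\delta\in\calO_{E'}[[K]]$ in the image of $u$. Each $b\in E'[K/K_r]$ gives a $K$-linear map $x\mapsto u(x)b$ from $M$ to $E'[K/K_r]$. By Proposition \ref{prop:control}(ii), it is zero or a $\beta$-eigenvector of $\Fr$. So $h_r$ is at least the rank of left multiplication by $\delta$ on $E'[K/K_r]$.

Harris's theorem says that the $K_r$-coinvariants of a finitely generated torsion module over $\Z_\ell[[K]]$ have $\Z_\ell$-rank $O([K:K_r]^{1-1/\dim K})$; see \cite{Har79} and \cite[Theorem 2.1]{BLLS14}. Apply it to the torsion right module $\calO_{E'}[[K]]/\delta\,\calO_{E'}[[K]]$. We obtain $h_r\ge(1-o(1))[K:K_r]$, which contradicts \eqref{eq:sublinear}.
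\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Regard $M_E=M\otimes_{\Z_\ell}E$ as a module over $\Lambda_E[t]$, with the central variable $t$ acting by $\Phi$. It has a filtration
\[
0=M_0\subset M_1\subset\dots\subset M_a=M_E
\]
with cyclic quotients $M_i/M_{i-1}\cong\Lambda_E[t]/\mathcal J_i$. The ring $\Lambda_E[t]$ is Noetherian, so we can choose finitely many generators of each left ideal $\mathcal J_i$. Let $S\subset\Lambda_E$ be the $E$-span of all the coefficients of all these generators. It is finite-dimensional, and it does not depend on $k$ or $\alpha$.

Now fix $k$ and $\alpha$. Choose a finite extension $E'/E$ containing $\alpha$, and put $\beta=\alpha\mu^{-k}$. We claim that, for each $i$, one of the chosen generators $Q_i$ of $\mathcal J_i$ satisfies $Q_i(\beta)\neq0$ in $\Lambda_{E'}$.

Suppose that this fails for some $i$. Then $(M_i/M_{i-1})\otimes_EE'$ has the quotient $\Lambda_{E'}$, with $t$ acting by $\beta$. Let $\mathcal D$ be the skew field of fractions of $\Lambda_{E'}$, which is flat over $\Lambda_{E'}$. The finite-dimensional $\mathcal D$-vector space $\mathcal D\otimes_{\Lambda_E}M_E$ has a non-zero $\Phi$-stable subquotient killed by $\Phi-\beta$. So $\Phi-\beta$ is not surjective on it, and there is a non-zero $\mathcal D$-linear form $u$ on it with $u\circ\Phi=\beta u$. Multiplying $u$ on the right by a common denominator, we arrange that $u(M)\subset\Lambda_{E'}$. This contradicts Proposition \ref{prop:noconstant}, and the claim follows.

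Let $t$ act on $W_k\otimes_EE'$ by $\beta$. By Proposition \ref{prop:control}(i) and the left exactness of $\Hom$,
\begin{align*}
m(W_k,\alpha)&\le\dim_{E'}\Hom_{\Lambda_E[t]}(M_E,W_k\otimes_EE')\\
&\le\sum_{i=1}^a\dim_{E'}\ker\big(Q_i(\beta)\mid W_k\otimes_EE'\big).
\end{align*}
Each $Q_i(\beta)$ is a non-zero element of $S\otimes_EE'$. Proposition \ref{prop:kernel} therefore gives
\[
m(W_k,\alpha)\le a\,e\,(ck+1)^{d-1},
\]
with $a$, $e$ and $c$ independent of $k$ and $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
By Igusa's theorem \cite{Igu59}, the geometric monodromy group of a non-isotrivial elliptic curve is open in $\SL_2(\Z_\ell)$. So Theorem \ref{thm:main}(i) applies with $n=2$. The statement on Selmer groups follows from \eqref{eq:selmer} below.
\end{proof}

\section{Applications to cycles and to Galois representations}\label{s:app}

In this section, we pass from a single eigenvalue to all Tate classes, and then from finite fields to number fields.

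\subsection{Selmer groups and Tate classes}\label{ss:tate}

Let $A/F$ be a non-isotrivial elliptic curve, and let $k$ be odd. Since $\ell\neq p$, the Selmer group $H^1_f(F,V_k)$ consists of the classes in $H^1(G_F,V_k)$ that are trivial on all inertia groups. The representation $V_k$ has no geometric invariants. Hence inflation-restriction gives
\begin{equation}\label{eq:selmer}
H^1_f(F,V_k)\cong H^1_!(V_k)^{\Fr=1}.
\end{equation}
The space of Tate classes is $\mathcal T_k:=\bigcup_{N\ge1}H^1_!(V_k)^{\Fr^N=1}$.

\begin{theorem}\label{thm:tate}
The dimension of $\mathcal T_k$ is bounded independently of $k$.
\end{theorem}

\begin{proof}
The space $\mathcal T_k\otimes\bar\Q_\ell$ is the direct sum of the eigenspaces of $\Fr$ for roots of unity $\zeta$. By Theorem \ref{thm:elliptic}, it suffices to bound the order of the $\zeta$ that occur.

Choose a prime $\ell'\notin\{p,\ell\}$. We may replace $F$ by $F(A[\ell\ell'])$, since this only raises $\zeta$ to a fixed power. Then $q\equiv1\pmod{\ell\ell'}$, by the Weil pairing. Let $U\subset C$ be an affine open subcurve of good reduction. The Euler product
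\[
L_k(T)=\prod_{x\in|U|}\det\big(1-T^{\deg x}\Fr_x\mid\Sym^kV\big)^{-1}
\]
has integer coefficients. The groups $H^0_c$ and $H^2_c$ of $\Sym^kV$ on $U_{\bar\F_q}$ vanish, so $L_k(T)$ is the polynomial $\det(1-T\,\Fr\mid H^1_c(U_{\bar\F_q},\Sym^kV))$. The parabolic cohomology is a quotient of $H^1_c$. Thus $\zeta q^{(k+1)/2}$ is a reciprocal root of $L_k$.

The characteristic polynomial of each $\Fr_x$ on $V$ is congruent to $(T-1)^2$ modulo $\ell\ell'$. Therefore
\[
L_k(T)\equiv Z(U,T)^{k+1}\pmod{\ell\ell'},
\]
where $Z(U,T)$ is the zeta function of $U$. It follows that the reduction of $\zeta$ modulo a prime above $\ell$ is a reciprocal zero of the fixed rational function $Z(U,T)$ modulo $\ell$. So there is an integer $N_\ell\ge1$, independent of $k$, such that $\zeta^{N_\ell}$ has $\ell$-power order. In the same way $\zeta^{N_{\ell'}}$ has $\ell'$-power order. Hence $\zeta^{N_\ell N_{\ell'}}=1$.
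\end{proof}

\begin{corollary}\label{cor:cycles}
The projections to $H^1(U_{\bar\F_q},V_k)$ of the classes of cycles of codimension $(k+1)/2$ on $\calA^k_{\bar\F_q}$ span a space of dimension bounded independently of the odd integer $k$.
\end{corollary}

\begin{proof}
The projection is an idempotent in the group algebra of $\{\pm1\}^k\rtimes S_k$, which acts on $\calA^k$ over $\F_q$. Every cycle is defined over a finite field, so the projection of its class is fixed by a power of $\Fr$. The quotient $H^1(U_{\bar\F_q},V_k)/H^1_!(V_k)$ embeds in the sum of the groups $H^1(I_v,V_k)=(V_k)_{I_v}(-1)$ over the geometric points outside $U$. Since $V_k$ is pure of weight $-1$, these have weights at least $1$ \cite[\S1.8]{Del80}. So the projection lies in $\mathcal T_k$.
\end{proof}

\begin{remark}\label{rem:CM}
The spaces $\mathcal T_k$ need not vanish for large $k$. Take an imaginary quadratic field of discriminant $-\Delta<-4$ and class number $h$, in which $p>3$ is inert. Let $A$ be the universal elliptic curve over $Y_1(9\Delta)_{\F_p}$. For every odd $k$ there are at least $h$ Hecke characters of infinity type $(k+1,0)$ and conductor dividing $3$. Their theta series are distinct cuspidal eigenforms of weight $k+2$ with $T_p$-eigenvalue $0$. By the Eichler--Shimura relation \cite{Del71}, each contributes a two-dimensional space on which $\Fr^2$ is $p^{k+1}$ times a root of unity. Thus $\dim\mathcal T_k\ge2h$ for all odd $k$.
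\end{remark}

\subsection{Multiplicities over number fields}

Let $L$ be a number field, and let $f:\calA\to U$ be a non-isotrivial elliptic curve over a smooth geometrically connected curve $U/L$. Let $j:U\hookrightarrow C$ be the smooth compactification, and put
\[
H_k:=H^1\big(C_{\bar L},\,j_*\Sym^kR^1f_*\bar\Q_\ell\big).
\]

\begin{theorem}\label{thm:scholl}
There is a constant $B$ such that $\dim\Hom_{G_L}(\tau,H_k)\le B$ for all $k\ge1$ and all irreducible $\bar\Q_\ell$-representations $\tau$ of $G_L$.
\end{theorem}

\begin{proof}
Choose a finite place $v\nmid\ell$ of $L$ over whose valuation ring $C$, the divisor $C\smallsetminus U$ and $\calA$ have smooth models. We also require the $j$-invariant to stay non-constant on the special fibre. All but finitely many places have these properties, and they do not involve $k$.

The symmetric powers of $R^1f_*\bar\Q_\ell$ are tame along the boundary, by Abhyankar's lemma. By \cite[Expos\'e XIII]{SGA1}, the representation $H_k$ is unramified at $v$ and is identified with the parabolic cohomology of the special fibre, compatibly with Frobenius.

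If $\tau^{\oplus m}$ embeds in $H_k$, then any eigenvalue of $\Fr_v$ on $\tau$ has an eigenspace of dimension at least $m$ in $H_k$. Theorem \ref{thm:elliptic}, applied to the special fibre, bounds $m$. Here it is essential that the bound is uniform in the eigenvalue.
\end{proof}

\end{document}
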